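# Contact rigidity of toric five-manifolds with vanishing first Chern class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two good toric contact 5-manifolds with $c_1=0$ are contactomorphic if and only if their toric diagrams are equivalent. This solves the Boyer–Pati equivalence problem for all toric contact structures with $c_1=0$ on $S^2\times S^3$. In particular the structures $Y^{p,q}$ are pairwise non-contactomorphic, which corrects the previously stated classification. For $c_1\ne0$ we construct equivalences in the full four-parameter family.

## 1. Introduction

Call a quadruple $\mathbf p=(p_1,p_2,p_3,p_4)$ of positive integers *admissible* if $\gcd(p_i,p_j)=1$ for $i\le2<j$. Let $\mathcal D_{\mathbf p}$ be the contact reduction of $S^7$ by the circle with weights $(p_1,p_2,-p_3,-p_4)$. These are the toric contact structures on $S^3$-bundles over $S^2$, and $c_1(\mathcal D_{\mathbf p})=p_1+p_2-p_3-p_4$. Those with $c_1=0$ underlie the Sasaki–Einstein manifolds $L^{a,b,c}$. They include $Y^{p,q}=\mathcal D_{p-q,p+q,p,p}$, for coprime $0<q<p$.

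More generally, a *toric diagram* is a convex lattice polygon $\Delta\subset\mathbb R^2$ whose only boundary lattice points are its vertices. It defines a toric contact 5-manifold $M_\Delta$. These are exactly the good (Reeb type) toric contact 5-manifolds with $c_1=0$ [L1, AMR].

### Previous results

* Boyer and Pati [BP, Theorem 1] distinguish the structures $\mathcal D_{p_1,p_2,l,l}$ by $p_1+p_2$, using contact homology. They leave the general $c_1=0$ case open. Abreu and Macarini [AM] had distinguished an infinite family of the $Y^{p,q}$.
* Abreu, Macarini and Moreira showed that the contact Betti numbers of $M_\Delta$ are equivalent to the Ehrhart polynomial of $\Delta$ [AMM2]. They refined these numbers by free homotopy classes when $\pi_1\neq1$ [AMM1].
* Abreu, Macarini and Rocha-Neves [AMR] obtain rigidity for special diagrams that are determined by their Ehrhart polynomials.
* Lerman [L2] and Boyer [Bo] found contactomorphic but torically inequivalent circle bundles over Hirzebruch surfaces, with $c_1\neq0$.

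On $S^2\times S^3$ with $c_1=0$, all these invariants see only $p_1+p_2$.

### New results

**Theorem A.** $M_\Delta$ and $M_{\Delta'}$ are contactomorphic if and only if $\Delta$ and $\Delta'$ are equivalent under $GL_2(\mathbb Z)\ltimes\mathbb Z^2$.

**Corollary B.**

1. If $c_1(\mathcal D_{\mathbf p})=0$, then $\mathcal D_{\mathbf p}\cong\mathcal D_{\mathbf p'}$ if and only if $\{\{p_1,p_2\},\{p_3,p_4\}\}=\{\{p'_1,p'_2\},\{p'_3,p'_4\}\}$.
2. $Y^{p,q}\cong Y^{p',q'}$ if and only if $(p,q)=(p',q')$.
3. The contactomorphism group of $M_\Delta$ contains exactly one conjugacy class of 3-tori.

**Theorem C.** Let $(p_1,p_2,p_3,p_4)$ and $(p_1',p_2',p_3,p_4)$ be admissible, with
$$p_1+p_2=p_1'+p_2',\qquad p_1'\equiv p_1 \pmod{p_3},\qquad p_1'\equiv p_2\pmod{p_4}.$$
Then the two contact structures are contactomorphic.

For example, $\mathcal D_{1,11,2,3}\cong\mathcal D_{5,7,2,3}$. When $p_3=p_4$, Theorem C gives the equivalences of Lerman and Boyer. We do not claim a classification for $c_1\ne0$.

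**Relation to [BP].** Theorems 2 and 3 of [BP] imply that $Y^{p,q}\cong Y^{p,q'}$ for all $q,q'$. By Corollary B this already fails for $Y^{3,1}$ and $Y^{3,2}$. The gap is the lemma in [BP, §4.4], which asserts that Karshon's symplectomorphism between Hirzebruch surfaces $S_n\to S_{n'}$ preserves the two branch divisors. Those divisors have self-intersections $\pm n$ and $\pm n'$, so no diffeomorphism does this when $n\ne n'$.

### Method

A contactomorphism turns the central torus orbit of one cone into a monotone Lagrangian torus in a vector space presenting the other cone. Its disc potential defines a polynomial map between the spaces of curves with Newton polygons $\Delta'$ and $\Delta$ (§4). Floer theory forces this map to respect discriminants (§3). An Euler characteristic argument then makes it affine in the interior coefficients (§§5–6). We use neither contact homology nor virtual techniques.

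Counting discs upstairs follows Woodward's quasimap Floer theory [Wo]. Section 3 uses Borel spaces as in [KLZ, Ca] and a version of Seidel's loop argument [Se], in the spirit of Teleman [Te]. Its conclusion is the Horn–Kapranov parametrisation of the discriminant [Kap].

## 2. The cones

Place $\Delta$ at height one in $\mathbb R^3$ and let $\sigma$ be the cone over it. Write its set of lattice points as $A=V\sqcup A^\circ$, the vertices and the interior points. Put $b=|V|$ and $g=|A^\circ|$. Twice the area of $\Delta$ is $N=2g+b-2$. Primes will refer to $\Delta'$.

Let $\Lambda$ be the kernel of the surjection $\mathbb Z^A\to\mathbb Z^3$. Let $G\subset(S^1)^A$ be the subtorus with $\pi_1G=\Lambda$. It acts on $\mathbb C^A$ with determinant one. The zero level of its moment map, minus the origin, is
$$P=\{z:\ \pi|z_m|^2=\langle\xi,m\rangle\text{ for all }m\in A,\text{ for some }\xi\in\sigma^\vee\setminus0\}.$$
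On $P$, only coordinates belonging to a single edge can vanish, so $G$ acts freely. The standard Liouville form descends to a form $\vartheta$ on $X^*=P/G$. This is the symplectization of $M_\Delta$ [L1].

Let $\varpi:\mathbb C^A\to X=\mathbb C^A/\!/G_{\mathbb C}$ be the affine quotient. Then $X=X^*\cup\{o\}$, and over $X^*$ the map $\varpi$ is the complexification of the principal bundle $P$. For an edge $e$ with primitive normal $u_e\in\sigma^\vee$, put $\chi_e=\prod z_m^{\langle u_e,m\rangle}$. The toric charts
$$X_e=\{\chi_e\ne0\}\cong\mathbb C^2\times\mathbb C^*$$
cover $X^*$.

The classes of the divisors $D_v=\{z_v=0\}$, $v\in V$, span $H^2(X^*;\mathbb Q)$ and pull back to zero on $P$. Moreover [L3],
$$b_2(M_\Delta)=b-3,\qquad \pi_1(M_\Delta)=\mathbb Z^3/\langle V\rangle .$$

The "if" part of Theorem A is immediate. For the converse, a contactomorphism gives $b=b'$.

**Triangles.** If $b=3$, then $M_\Delta$ is a lens space $S^5/\mathbb Z_N$. Its weights $a_1,a_2,a_3$ are units with sum zero modulo $N$, so $N$ is odd. Up to order and a common unit, the weights determine $\Delta$. Diffeomorphic lens spaces have the same weights up to order, a common unit and signs [Mi, §12]. Both triples sum to zero, so unequal signs would give $2a_i\equiv0$ for some $i$, forcing $N=1$. This proves Theorem A for $b=3$.

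From now on $b=b'\ge4$.

## 3. Potentials of invariant Lagrangian tori

We use the pearl complex of Biran and Cornea [BC1], with orientations and twisted coefficients as in [BC2]. Our ambient manifolds $W$ are smooth affine varieties with exact Kähler forms. Almost complex structures are standard outside a compact set. The maximum principle then confines discs to a compact set, and there are no sphere bubbles.

Let $K\subset W$ be a closed, connected, oriented, spin, monotone Lagrangian. Let $n_\beta$ be the signed count of Maslov 2 discs in class $\beta$ through a point of $K$. Fix a character $y$ of $\pi_2(W,K)$. The cohomological pearl complex is a free $\mathbb C[\hbar]$-module on the critical points of a Morse function, with $\deg\hbar=2$. A disc of class $\beta$ and Maslov index $2j$ has weight $y(\beta)\hbar^j$. We need the following facts.

* **(F1)** The differential and product deform the Morse ones and satisfy the Leibniz rule. The cohomology $QH$ is a unital ring. For a perfect Morse function and $\alpha$ of degree one,
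$$d\alpha=\pm\hbar\sum n_\beta\,y(\beta)\langle\alpha,\partial\beta\rangle\cdot1 .$$
* **(F2)** Acting on the unit gives a unital ring map $CO:H^*(W)\to QH$. For a class dual to a submanifold $Z$, it counts parametrised discs $u$ with $u(0)\in Z$, followed by a pearl trajectory from $u(1)$ to a critical point.
* **(F3)** If $K$ is displaceable, then $QH[\hbar^{-1}]=0$.

Now let $G\subset(S^1)^n\cap SU(n)$ be a subtorus, with $\pi_1G=\Lambda\subset\mathbb Z^n$. For a nonempty set $I\subset\{1,\dots,n\}$, put
$$U=\{z\in\mathbb C^n:z_i\ne0\text{ for }i\notin I\}.$$
Let $K\subset U$ be a $G$-invariant Lagrangian torus in the zero level of the moment map. Assume that $K\cong T^3\times G$ equivariantly, and that its Maslov class is twice its Liouville class. Give $K$ the spin structure of the translation-invariant framing. Index the disc counts $n^U_\beta$ in $U$ by $\beta\in H_1(K)$.

**Proposition 1.** For a character $y:H_1(K)\to\mathbb C^*$, put $\lambda=\sum n_\beta^U\,y(\beta)\,\beta\in H_1(K;\mathbb C)$.

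1. $\lambda\ne0$.
2. Suppose $\lambda\in\Lambda\otimes\mathbb C\subset\mathbb C^n$. Then for all $\nu,\nu'\in\mathbb Z_{\ge0}^I$ with $\nu-\nu'\in\Lambda$,
$$\prod_i\lambda_i^{\nu_i}=y(\nu-\nu')\prod_i\lambda_i^{\nu_i'}.$$

*Proof.* If $\lambda=0$, then (F1) shows that the pearl differential of $K$ vanishes. But translation in a coordinate $i\in I$ displaces $K$, contradicting (F3). This proves (1).

For (2), put $\ell=\sum\nu_i=\sum\nu_i'$. Fix an even integer $k>\ell+1$.

*Step 1: the Borel space.* Write $G=(S^1)^r$ and set
$$Q=\Big\{(a,a')\in\mathbb C^k\times\mathbb C^k:\sum a_ja'_j=1\Big\}^r,\qquad \mathbb S=\{a'=\bar a\}=(S^{2k-1})^r\subset Q.$$
Each factor of $G_{\mathbb C}$ acts on its factor of $Q$ by $(ta,t^{-1}a')$. Define
$$W=(U\times Q)/G_{\mathbb C},\qquad \hat K=(K\times\mathbb S)/G\cong T^3\times\mathbb S .$$
The smooth affine variety $W$ is open in the Kähler reduction of $\mathbb C^n\times Q$ at level zero, so it is exact. The submanifold $\hat K$ is Lagrangian.

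A disc on $\hat K$ lifts to $(U\times Q,K\times\mathbb S)$ and so has a class in $H_1(K)$. This class computes its area and Maslov index, because $Q$ retracts to $\mathbb S$. Thus $\hat K$ is monotone, and $y$ weights its discs.

The holomorphic bundle $W\to Q/G_{\mathbb C}$ has fibre $U$. It restricts to a $K$-bundle $\hat K\to B=(\mathbb{CP}^{k-1})^r$. The invariant vertical framing and the spin structure of $B$ give $\hat K$ a spin structure. It is preserved by the fibrewise $G$-action.

The base $B$ is an exact Lagrangian. So all discs lie in fibres whenever the projection is holomorphic. Choose such an almost complex structure that is generic on one fibre. Discs in that fibre are regular in $W$, since their normal operator is the standard $\bar\partial$ with constant real boundary condition. Hence $\hat K$ has the disc counts $n^U_\beta$, up to a common sign.

*Step 2: $\hbar^\ell\cdot1\ne0$ in $QH(\hat K)$.* Use a perfect Morse function. We have $H_1(\hat K)=H_1(K)/\Lambda$, so the hypothesis and (F1) show that degree one classes are cocycles. In degrees below $2k-1$, their products and the unit span the complex over $\mathbb C[\hbar]$, because they do so modulo $\hbar$. So $d=0$ in these degrees, and $\hbar^\ell\cdot 1$ is not a coboundary.

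*Step 3: divisor classes.* The coordinate $z_i$ is a section of a line bundle $\mathcal L_i$ on $W$. Put $d_i=c_1(\mathcal L_i)$. The $G$-bundle $K\times\mathbb S\to\hat K$ is trivial, so $d_i$ is dual to the zero set $Z_i$ of a smooth section that does not vanish on $\hat K$.

The number $Z_i\cdot\beta$ is the winding number along $\beta$ of the corresponding equivariant function on $K\times\mathbb S$. This is a homomorphism on $H_1(K)$ whose restriction to $\Lambda$ is the $i$-th coordinate. By (F2),
$$CO(d_i)=\pm\hbar\sum n^U_\beta\, y(\beta)(Z_i\cdot\beta)\cdot1=\pm\lambda_i\hbar\cdot1,$$
with a sign independent of $i$.

*Step 4: $CO(\prod d_i^{\nu_i})=y(\nu-\nu')\,CO(\prod d_i^{\nu'_i})$.* Take the generic $J$ defining the pearl complex close to the standard structure. Give the disc $D$ area $1/2$. Consider tame almost complex structures $\hat J$ on $D\times W$ which

* make the projection to $D$ holomorphic,
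* are standard outside a compact set, and
* restrict to $J$ on the fibre over $1$.

In (F2) we may replace the disc $u$ by a $\hat J$-holomorphic section with boundary on $\hat K$, for generic $\hat J$. Indeed, such sections are regular. Their projections to $W$ have integral area greater than $-1/2$, hence nonnegative Maslov index. Deleting a bubble at a boundary point other than $1$ lowers the index by at least two, so such bubbles do not occur in moduli spaces of dimension at most one. Bubbles at $1$ cancel against the shrinking of the first flow segment. The count is therefore a cocycle, and a path from $\hat J$ to $i\times J$ shows that its class is the one in (F2).

Choose $\hat J$ standard over $|\zeta|\le1/2$. Perturbations over the remaining annulus suffice for transversality, including that of the evaluation at $1$ and of the jets at $0$. These jets converge under Gromov convergence, since there are no sphere bubbles. Consider the condition
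$$z_i\circ u\text{ vanishes to order at least }\nu_i\text{ at }0,\quad\text{for all }i.\tag{$*_\nu$}$$
In the space of holomorphic jets, this is the transverse zero set of a section of the pullback of $\bigoplus\mathcal L_i^{\oplus\nu_i}$. The section is given by covariant derivatives of the $z_i\circ u$. Homotope it to the pullback of a generic section on $W$. The same cobordism argument shows that the count with condition $(*_\nu)$ represents $CO(\prod d_i^{\nu_i})$.

Now use the fibrewise torus action to define
$$\Xi(\zeta,w)=(\zeta,\zeta^{\nu'-\nu}w).$$
This is a biholomorphism of $(D\setminus0)\times W$. It preserves $\partial D\times\hat K$ and is the identity over $1$. If $\hat J$ is close enough to the standard structure, then $\Xi_*\hat J$ extends over $0$ to another structure of the allowed kind.

The map $u\mapsto u'=\zeta^{\nu'-\nu}u$ is a bijection from $\hat J$-sections satisfying $(*_\nu)$ to $\Xi_*\hat J$-sections satisfying $(*_{\nu'})$. It preserves regularity, the Maslov index and $u(1)$. Also $[u]=[u']+(\nu-\nu')$ in $H_1(K)$.

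The bijection preserves orientations. The linearised constrained problem is a Cauchy–Riemann operator on the bundle of variations with the prescribed vanishing at $0$. Its orientation is the spin orientation of that operator, because the jet constraints are complex linear and interior. The map $\Xi$ identifies the two bundles, operators, boundary conditions and spin structures. This proves Step 4.

Since $CO$ is multiplicative, Steps 2–4 give (2). ∎

## 4. From a contactomorphism to a polynomial map

Suppose $M_\Delta\cong M_{\Delta'}$. Complex conjugation reverses the coorientation, so we may assume that coorientations are preserved. We obtain a diffeomorphism $\phi:X^*\to X'^*$ with $\phi^*\vartheta'=\vartheta$. It extends to a homeomorphism $X\to X'$.

Let $L\subset X^*$ be the torus orbit $\{\pi|z_m|^2=1\text{ for all }m\}/G$, so that $H_1(L)=\mathbb Z^3$. Let
$$K\subset P'\subset\mathbb C^{A'}$$
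be the preimage of $\phi(L)$. It is Lagrangian. Since $L$ lies in $X_e\simeq S^1$, the bundle $K\to L$ is trivial. Thus $K\cong T^3\times G'$, and there is an exact sequence
$$0\to\Lambda'\to H_1(K)\to\mathbb Z^3\to0,\qquad\beta\mapsto\bar\beta .$$
The Liouville class of $K$ is the height of $\bar\beta$.

For $v\in V$, let $\delta_v$ be the disc in $(X^*,L)$ obtained by filling in the circle of the coordinate $z_v$. It has boundary class $v$ and Maslov index 2. It meets $D_v$ once and misses the other divisors. Lift $\phi\circ\delta_v$ to $P'$, and let $\beta_v\in H_1(K)$ be the boundary class of the lift.

The Maslov class of $K$ is $2$ on each $\beta_v$ and $0$ on $\Lambda'$. These classes span $H_1(K;\mathbb Q)$, so the Maslov class is twice the Liouville class. Hence §3 applies to $K$. Let $n_\beta$ denote its disc counts in $\mathbb C^{A'}$.

**Lemma 2.** The classes $\beta_v$ are linearly independent.

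*Proof.* Suppose $\sum k_v\beta_v=0$. The corresponding sum of lifted discs closes up, with a chain in $K$, to a cycle in $P'$. Its image in $X'^*$ is rationally null-homologous, because $H^2(X'^*;\mathbb Q)$ pulls back to zero on $P'$. After applying $\phi^{-1}$, this image has intersection number $k_v$ with $D_v$. So $k_v=0$. ∎

**Proposition 3.** If $n_\beta\ne0$, then $\bar\beta\in A$. For each vertex $v$, the only class over $v$ with nonzero count is $\beta_v$, and $n_{\beta_v}=\pm1$.

*Proof. Step 1: structures on the cone.* Let $j_0$ be the complex structure of $X'^*$, and let $j_1$ be the push-forward under $\phi$ of that of $X^*$. Each is dilation invariant and satisfies $\vartheta'=-dr\circ j$ for a positive homogeneous function $r$. Such pairs $(j,r)$ correspond to a contact form together with a compatible complex structure on the contact distribution. So we may join them by a path $(j_t,r_t)$.

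Choose a cutoff $\rho:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $\tau\in[0,1]$, define $j^\tau$ and $\psi_\tau$ by substituting $t=\tau\rho(\epsilon\log r_0)$ into $j_t$ and $r_t$. By homogeneity,
$$-d(d\psi_\tau\circ j^\tau)=d\vartheta'+O(\epsilon)$$
uniformly in the cone metric. So $\psi_\tau$ is strictly plurisubharmonic on $X'^*$ for small $\epsilon$.

Every $j^\tau$ equals $j_0$ on $O_0=\{r_0<e^{-2/\epsilon}\}$. Outside $O_1=\{r_0<e^{-1/\epsilon}\}$ we have $j^1=j_1$.

Lift $j^\tau$ to $\varpi'^{-1}(X'^*)$, using the $G'_{\mathbb C}$-invariant extension of the connection $TP'\cap iTP'$ and the standard structure on the fibres. The lift of $j_0$ is standard. So the lifts extend to smooth almost complex structures $J_\tau$ on $\mathbb C^{A'}$, with $J_0$ standard.

*Step 2: $J_1$ computes $n_\beta$.* Let $u$ be a $J_\tau$-holomorphic disc on $K$. The function $\psi_\tau\circ\varpi'\circ u$ is continuous, nonnegative, and subharmonic away from its zeros. It is therefore subharmonic, and $\varpi'u$ stays in a fixed compact subset of $X'$.

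We next bound $u$ itself. Fix $m\in A'$. For each edge $e$, choose a monomial $s_e$ with the same $G'$-weight as $z_m$ that does not involve the two coordinates of $e$. To obtain one, multiply $z_m$ by an invariant Laurent monomial that cancels those coordinates, and then by a high power of $\chi_e$. Put
$$\varphi_m=\log\Big(|z_m|^2+\sum_e|s_e|^2\Big).$$
This function is plurisubharmonic over $O_0$.

Over $X'^*$, it is the sum of a smooth function on the base and a function that vanishes on $P'$ and transforms by the log-modulus of a character. For the second summand, $dd^c$ is a pulled-back curvature form. So the $J_\tau$-Levi form of $\varphi_m$ is pulled back from $X'^*$. For large $C$, the function $\varphi_m+C\psi_\tau\circ\varpi'$ is therefore plurisubharmonic over our compact set. This bounds $|z_m\circ u|$. All discs thus lie in the interior of one ball, independent of $\tau$.

Choose a nondecreasing cutoff $h(r_0)$ that vanishes near $o$ and equals $1$ near the complement of $O_0$. For large $C'$, the form
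$$\Omega=\omega_{\rm st}+C'\,\varpi'^*d(h\vartheta')$$
tames every $J_\tau$ on the ball. Over $O_0$ this holds because the added term is semipositive. Elsewhere it holds because that term is positive on the base and $\omega_{\rm st}$ is positive on the fibres.

The torus $K$ is Lagrangian and monotone for $\Omega$. So its Maslov 2 discs have minimal area, cannot bubble, and are simple [La]. The usual cobordism argument, applied inside the ball to a small perturbation of the path $J_\tau$, shows that $J_1$ computes $n_\beta$ in every class whose $J_1$-discs are regular.

*Step 3: the discs for $J_1$.* For an edge $e$ of $\Delta$, the function $|\chi_e|$ has a constant value $a_e>0$ on $L$. Choose $\epsilon$ so small that $|\chi_e|<a_e/3$ on $\phi^{-1}(O_1)$ for every $e$.

Let $u$ be a Maslov 2 disc of class $\beta$, and put $\bar u=\phi^{-1}\varpi'u$. The function
$$\max\{\log|\chi_e\circ\bar u|,\ \log(a_e/2)\}$$
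is subharmonic on $D$ and constant on $\partial D$. Its outward normal derivative integrates to $2\pi\langle u_e,\bar\beta\rangle$. Hence $\langle u_e,\bar\beta\rangle\ge0$. By Hopf's lemma, equality forces $|\chi_e\circ\bar u|\equiv a_e$. Since $\bar\beta$ has height one, $\bar\beta\in A$.

Suppose $\bar\beta=v$ is a vertex, and take an edge $e$ containing $v$. Then $\bar u$ avoids $\phi^{-1}(O_1)$. It is a holomorphic disc in $X_e=\mathbb C^2\times\mathbb C^*$, with boundary of class $(1,0,0)$ on a product torus. So it is a torus translate of $\delta_v$. Conversely, these translates avoid $\phi^{-1}(O_1)$ and are regular, and exactly one passes through each point of $L$.

Lifting such a disc means solving an inhomogeneous $\bar\partial$-equation for a map $(D,\partial D)\to(\mathfrak g'_{\mathbb C},\mathfrak g')$. That operator is onto, with kernel $\mathfrak g'$. So the lifts are regular and form one $G'$-orbit. They have class $\beta_v$, and exactly one such disc passes through each point of $K$. ∎

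Let $\mathcal P=(\mathbb C^*)^V\times\mathbb C^{A^\circ}$. We regard $c\in\mathcal P$ as the Laurent polynomial $c(x)=\sum c_mx^m$ on $(\mathbb C^*)^3$. It is linear in $x_3$, so it vanishes at its critical points. These lie exactly over the singular points of the curve $\{c=0\}\subset T=(\mathbb C^*)^2$. The torus $(\mathbb C^*)^3$ acts on $\mathcal P$ by rescaling the variables.

**Proposition 4.** There is a morphism $\Phi:\mathcal P'\to\mathcal P$ with the following properties.

* **(a)** The vertex coefficients of $\Phi(c)$ depend only on those of $c$. The map sending $(t,c)\in(\mathbb C^*)^3\times\mathcal P'$ to the vertex coefficients of $t\cdot\Phi(c)$ is a submersion to $(\mathbb C^*)^V$.
* **(b)** If $x$ is a critical point of $\Phi(c)$, then $c$ has a critical point $x'$ such that
$$\frac{\partial\Phi}{\partial c_m}(c)(x)=x'^{\,m}\tag{1}$$
for every $m\in A'$ with $c_m\ne0$.

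*Proof.* Extend the inclusion $\Lambda'\subset\mathbb Z^{A'}$ to a homomorphism $\iota:H_1(K)\to\mathbb Z^{A'}$. For $m\in A'^\circ$, the coordinate $z_m$ has no zero on $P'$, and we take $\iota_m$ to be its winding number. Define
$$\Phi(c)(x)=\sum_\beta n_\beta\,c^{\iota(\beta)}x^{\bar\beta}.$$

Compute $n_\beta$ with a structure that is standard near the hyperplanes $z_m=0$, $m\in A'^\circ$. By positivity of intersections, every disc has $\iota_m(\beta)\ge0$, with equality exactly when it misses that hyperplane. Also $\iota_m(\beta_v)=0$, since $\beta_v$ bounds in $P'$. Together with Proposition 3, this shows that $\Phi$ is a morphism to $\mathcal P$. The map $\beta\mapsto(\iota\beta,\bar\beta)$ is injective, so Lemma 2 gives (a).

For (b), let $I\supset V'$ be the support of $c$. Apply Proposition 1 with
$$y(\beta)=x^{\bar\beta}\prod_{m\in I}c_m^{\iota_m(\beta)}.$$
Then $\Phi(c)(x)=\sum n^U_\beta y(\beta)$, and criticality of $x$ says that $\lambda\in\Lambda'\otimes\mathbb C$. If $\eta_m$ denotes the left side of (1), then $\lambda_m=\iota_m(\lambda)=c_m\eta_m$. Proposition 1 now gives $\eta^\nu=\eta^{\nu'}$ whenever $\nu,\nu'\in\mathbb Z^I_{\ge0}$ and $\nu-\nu'\in\Lambda'$.

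Since $\lambda\ne0$ and $\sum\lambda_mm=0$, the support of $\lambda$ is not contained in an edge. The sum of its elements is therefore interior to $\sigma'$. Some positive multiple of this sum is a positive integer combination of all elements of $I$. The resulting relation shows that $\eta_m\ne0$ for all $m\in I$.

Thus $m\mapsto\eta_m$ defines a character of the lattice spanned by $I$. Extend it to $x'\in(\mathbb C^*)^3$. The equation $\sum c_mx'^{\,m}m=0$ says that $x'$ is critical for $c$. ∎

## 5. Curves with Newton polygon $\Delta$

For $f\in\mathcal P$, consider the closure of $\{f=0\}$ in the projective toric surface of $\Delta$. It is connected and has arithmetic genus $g$. Because the edges are primitive, it meets each of the $b$ boundary divisors once and transversally, away from the fixed points. In particular it is reduced, and all its singular points lie in $T$.

Let $\Sigma\subset\mathcal P\times T$ be the variety of pairs consisting of a curve and a singular point on it. By the preceding paragraph, $\Sigma\to\mathcal P$ is finite. Translating the singular point to the identity gives
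$$\Sigma\cong T\times\big((\Lambda\otimes\mathbb C)\cap\mathcal P\big).$$
Since $b\ge4$, every point of $A$ occurs in some linear relation. So $\Sigma$ is irreducible of dimension $|A|-1$. Its image $\nabla\subset\mathcal P$ is an irreducible hypersurface, and is not a coordinate hyperplane.

**Lemma 5.** Let $g\ge1$. Some $f\in\mathcal P$ defines a curve with exactly $g$ singular points, all nodes, such that evaluation at the nodes is an isomorphism $\mathbb C^{A^\circ}\to\mathbb C^g$. A general member of $\nabla$ has exactly one singular point, a node.

*Proof.* Let $n_e\in\mathbb Z^2$ be the primitive inward edge normals. They sum to zero. For distinct $\alpha_e\in\mathbb C$, the map $\zeta\mapsto\prod(\zeta-\alpha_e)^{n_e}$ birationally parametrises a curve with Newton polygon $\Delta$. Failure of immersion at a given point imposes two independent conditions on the $\alpha_e$. So the general such map is an immersion of $\mathbb P^1$.

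Its normal bundle is $\mathcal O(b-2)$. Deformations are unobstructed, and sections take arbitrary values at any three points. A general deformation therefore has no tangent branches and no triple points, and so has $g$ nodes.

By adjunction, $\mathbb C^{A^\circ}$ is the space of sections of the dualizing sheaf. A section vanishing at all nodes gives a regular differential on $\mathbb P^1$, hence is zero. This proves the first claim. It also shows that the nodes can be smoothed independently. The second claim follows, since $\nabla$ is irreducible. ∎

We use three results on a smooth irreducible affine surface $S$, with logarithmic Kodaira dimension $\bar\kappa$ and Euler characteristic $e(S)$.

* **(S0)** If $\bar\kappa=0$, the quasi-Albanese map is dominant with irreducible general fibres [K2, Theorem 28; F].
* **(S1)** If $\bar\kappa=1$, then $S$ has a fibration with general fibre $\mathbb C^*$ [K1].
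* **(S2)** If $\bar\kappa=2$, then $e(S)>0$. This is a consequence of the logarithmic Miyaoka–Yau inequality [MT].

**Lemma 6.** Let $F=\sum_{j=0}^ds^jF_j$, with $d\ge1$ and $F_d\ne0$. Suppose that $F_0\in\mathcal P$ has coefficients algebraically independent over $\mathbb Q$, and that $F_j\in\mathbb C^{A^\circ}$ for $j\ge1$. If the hypersurface $S=\{F=0\}\subset\mathbb C\times T$ is smooth and $e(S)\le0$, then $d=1$ and $F_1$ is a monomial.

*Proof.* The curve $C=\{F_0=0\}$ is smooth and irreducible, and so is the general fibre of $S\to\mathbb C$. The vertex coefficients of $F$ are nonzero constants, so no factor of $F$ depends on $s$ alone. Hence $S$ is irreducible. The projection $S\to T$ is dominant of degree $d$, so $\bar\kappa(S)\ge0$. By (S2), $\bar\kappa(S)$ is $0$ or $1$.

For any integral coordinates $(x,y)$ on $T$, let $E$ be the set of $y$-exponents of points of $A$. Write $F_0=\sum_{k\in E}a_k(x)y^k$. Interior points have exponents strictly between $\min E$ and $\max E$, so $|E|\ge3$. Algebraic independence has two consequences:

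1. no two of the $a_k$ have a common zero in $\mathbb C^*$;
2. for $x_0\in\mathbb Q^*$, the numbers $a_k(x_0)$ are algebraically independent.

*Case $\bar\kappa=0$.* By (S0), the map $S\to T$ is a birational morphism followed by a degree $d$ isogeny $\tilde T\to T$. The inclusion $C=\{s=0\}\subset S$ lifts $C$ to $\tilde T$. The full preimage of $C$ in $\tilde T$ is nondegenerate for its two-dimensional Newton polygon, hence connected. A connected covering with a section has degree one, so $d=1$.

*Case $\bar\kappa=1$.* The general fibres in (S1) map onto translates of one subtorus. Choose coordinates in which these translates are $\{x=\text{const}\}$. For all but finitely many $x_0\in\mathbb Q^*$, the polynomial $F(s,x_0,y)$ has degree $d$ in $s$ and defines a smooth disjoint union of copies of $\mathbb C^*$.

On each copy $y$ is a nonconstant unit, so each copy is a finite unramified cover of the $y$-torus. Consequently
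$$F(s,x_0,y)=a\,y^k\prod_{i=1}^d(s-\rho_i(y)).$$
Here the $\rho_i$ are Laurent polynomials in a root of $y$, and their pairwise differences have no zeros.

Suppose $d\ge2$. The differences are monomials. They all have the same exponent $r$, as one sees by comparing any three roots. Thus
$$\rho_i=h(y)+\gamma_iy^r,\qquad \sum\gamma_i=0,$$
where the average $h$ is a Laurent polynomial in $y$. Inverting $y$ if necessary, assume $r\ge0$.

The top and bottom coefficients of $F(s,x_0,y)$ in $y$ do not depend on $s$. So every $\rho_i$ has a positive top exponent and a negative bottom exponent. In particular, all the $\rho_i$ share their bottom term with $h$. Call its exponent $-p$.

The elementary symmetric functions of the $\rho_i$ now show that $E-k$ contains the following distinct numbers:

* the exponents of $h$;
* $-2p,\dots,-dp$;
* the top exponent of $\prod\rho_i$.

Hence $|E|\ge|\operatorname{supp}h|+d$. On the other hand,
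$$F_0(x_0,y)=\pm y^k\prod_i\big(a^{1/d}h+a^{1/d}\gamma_iy^r\big)$$
has coefficients in a field generated by $|\operatorname{supp}h|+d-1$ numbers. This contradicts (2). So $d=1$ in this case too.

*Conclusion.* Let $Z=\{F_1=0\}\subset T$. Projecting $S$ to $T$ gives
$$e(S)=-e(Z)+\#(Z\cap C).$$
Each component of the normalization of $Z$ carries a nonconstant unit. It therefore has $e\le0$, with equality only for $\mathbb C^*$. Passing from the normalization to $Z$ cannot increase $e$.

So $e(S)\le0$ forces every component of $Z$ to be a translated subtorus $\{x=x_0\}$ disjoint from $C$. But then $F_0(x_0,y)$ is a monomial, contradicting (1) and $|E|\ge3$. Hence $Z$ is empty and $F_1$ is a monomial. ∎

## 6. Proof of Theorem A

Let $\Phi$ be given by Proposition 4. The inverse contactomorphism gives such a map in the opposite direction.

**Step 1: the image of $\Phi$ meets $\nabla$.** Otherwise we have a family of smooth curves with $b$ marked points over the universal cover $\mathbb C^{A'}$ of $\mathcal P'$. Teichmüller space is a bounded domain, so the classifying map is constant.

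The divisors of $x_1$ and $x_2$ on these curves are fixed combinations of the marked points. They determine $x_1$ and $x_2$ up to scalars. So the image of $\Phi$ lies in one $(\mathbb C^*)^3$-orbit. This contradicts Proposition 4(a), since $b\ge4$.

**Step 2: critical points correspond.** Let $Z=\mathcal P'\times_{\mathcal P}\Sigma$. It is nonempty and finite over $\mathcal P'$. It is cut out by three equations in $\mathcal P'\times T$, so each component has dimension at least $|A'|-1$. By Proposition 4(b), each component maps into $\nabla'$, and hence onto $\nabla'$. Thus
$$\Phi^{-1}(\nabla)=\nabla',$$
and the points with all $c_m\ne0$ are dense in $Z$.

Let $\Gamma\subset Z\times_{\mathcal P'}\Sigma'$ be the closed set on which the two sides of (1), as vectors indexed by all of $A'$, are proportional. Both projections of $\Gamma$ are finite. The projection to $Z$ has dense image, so it is onto. The projection to the irreducible variety $\Sigma'$ is then onto, by dimension. The proportionality factor is nonzero by Proposition 4(b), and can be absorbed in $x_3$ or $x_3'$.

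Therefore *every critical point $x$ of $\Phi(c)$ corresponds to a critical point $x'$ of $c$, and conversely, with (1) holding for all $m\in A'$.*

**Step 3: $g=g'$.** Suppose $g'\ge1$, and let $c^0\in\mathcal P'$ be the nodal curve of Lemma 5. By (a), $d\Phi_{c^0}$ maps $\mathbb C^{A'^\circ}$ to $\mathbb C^{A^\circ}$. By Step 2, an element of the kernel of this restriction vanishes at every node, and so is zero. Hence $g'\le g$, and by symmetry $g=g'$.

If $g=0$, both polygons are the unit square. If $g=1$, both are among the five polygons of smooth toric del Pezzo surfaces. These are distinguished by $b$, except for two quadrilaterals, which give $\pi_1=1$ and $\pi_1=\mathbb Z_2$. So assume $g\ge2$.

The map $(t,c)\mapsto t\cdot\Phi(c)$ is now a submersion at $(1,c^0)$, by (a) and the injectivity just proved. In particular it is dominant. The singular curves that do not have just one node lie in a torus-invariant subvariety of $\mathcal P$ of codimension at least two. By the submersion property, its preimage under $\Phi$ is a proper subvariety of $\nabla'$.

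**Step 4: $\Phi$ is affine in the interior coefficients.** Fix $m\in A'^\circ$ and a very general pair $(t,c)$. Put
$$F(s)=t\cdot\Phi(c+sx^m),\qquad S=\{F=0\}\subset\mathbb C\times T.$$
By Step 3, $F$ depends on $s$, and $F(0)$ has algebraically independent coefficients. By (a), only its interior coefficients vary. The surface $S$ is smooth, because (1) gives $\partial_sF\ne0$ at singular points of the fibres.

A general line in the direction $x^m$ misses any given subvariety of codimension two. So each singular fibre has exactly one node. The singular fibres occur where $c+sx^m\in\nabla'$, that is, where $-s$ is a critical value of $c/x^m$ on $T$. By Kouchnirenko's theorem [Ko], there are at most $N'=N$ such values.

Smooth fibres have Euler characteristic $2-2g-b=-N$, and a node adds one. Hence
$$e(S)\le-N+N=0 .$$

Lemma 6 applies. Since $\mathcal P'$ is irreducible, it gives identically
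$$\frac{\partial\Phi}{\partial c_m}=h_m(c)\,x^{\theta(m)},\qquad \frac{\partial h_m}{\partial c_m}=0,$$
for some $\theta(m)\in A^\circ$. By Step 3, $\theta:A'^\circ\to A^\circ$ is a bijection and $h_m\not\equiv0$. Equality of mixed partial derivatives then shows that $h_m$ depends only on the vertex coefficients.

**Step 5: recovering the polygon.** Take a general $f'\in\mathcal P'$ and put $f=\Phi(f')$. By Step 4, there are nonzero constants $h_m$ with
$$\Phi\Big(f'+\sum_{m\in A'^\circ}s_mx^m\Big)=f+\sum_{m\in A'^\circ}s_mh_mx^{\theta(m)}.$$
In particular we may assume that all coefficients of $f$ and $f'$ are nonzero.

Let $R\subset(\mathbb C^*)^3$ be the set of points that are critical for some member of $f+\mathbb C^{A^\circ}$. Define $R'$ in the same way. Our polynomials vanish at their critical points. So, by Step 2, each $x\in R$ corresponds to some $x'\in R'$, and conversely, with
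$$x'^{\,m}=h_mx^{\theta(m)}\quad(m\in A'^\circ),\qquad f'(x')=f(x).\tag{2}$$

A point $x$ lies in $R$ exactly when $\sum f_mx^m\,m$ lies in the complex span of $A^\circ$. There are two possibilities.

* *The interior points are not collinear.* Then they contain a unimodular triangle, so they generate $\mathbb Z^3$. Here $R=(\mathbb C^*)^3$.
* *The interior points are collinear.* Put them on the line $m_2=0$. Then $\Delta$ lies in the strip $|m_2|\le1$. Otherwise a vertex and two consecutive interior points would span a triangle containing an interior lattice point of $\Delta$ off the line. Thus
$$f=x_3\big(x_2\,\alpha(x_1)+\beta(x_1)+x_2^{-1}\gamma(x_1)\big),$$
where each of $\alpha,\gamma$ has one term or two consecutive terms. Here $R=\{x_2^2\alpha=\gamma\}$, which dominates the $(x_1,x_3)$-torus.

In both cases, no nontrivial character in the lattice spanned by $A^\circ$ is constant on $R$. The same holds for $R'$. By (2), $\theta$ preserves linear relations in both directions. It therefore extends to a height-preserving isomorphism between the saturated lattices spanned by $A'^\circ$ and $A^\circ$. After a unimodular change and a rescaling of the variables, we may assume that $\theta=\mathrm{id}$ and $h_m=1$.

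In the first case, (2) says that $x'=x$ and $f'=f$. So $\Delta'=\Delta$.

In the second case, $x_1'=x_1$ and $x_3'=x_3$. Over a general $x_1$, the values of $f/x_3$ on $R$ are $\beta\pm2\sqrt{\alpha\gamma}$. So (2) gives
$$\beta=\beta',\qquad\alpha\gamma=\alpha'\gamma'.$$
After the reflection $m_2\mapsto-m_2$ if necessary, $\alpha$ and $\alpha'$ have the same number of terms. After a shear fixing the line $m_2=0$, they have the same support. Then $\gamma$ and $\gamma'$ also have the same support. So $\Delta'=\Delta$. ∎

## 7. Proofs of Corollary B and Theorem C

**Corollary B.** Vanishing of $c_1$ is a contact invariant. If $c_1(\mathcal D_{\mathbf p})=0$, the diagram of $\mathcal D_{\mathbf p}$ is a quadrilateral whose vertices generate $\mathbb Z^3$. Up to sign, their only primitive relation is
$$p_1v_1+p_2v_2=p_3v_3+p_4v_4 .$$
So the diagram and $\{\{p_1,p_2\},\{p_3,p_4\}\}$ determine each other. Theorem A gives (1) and (2).

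For (3), the group $\pi_1(M_\Delta)$ is finite. By Lerman's classification [L1], every effective contact $T^3$-action on $M_\Delta$ is therefore of Reeb type, and so has a toric diagram. By Theorem A, that diagram is equivalent to $\Delta$. By [L1] again, the two tori are conjugate. ∎

**Theorem C.** The hypotheses are symmetric under exchanging the two quadruples, and under swapping the indices $1,2$ in both. So we may assume that $p_1$ is the least of $p_1,p_2,p_1',p_2'$. Then
$$p_1'=p_1+kp_3,\qquad p_2'=p_1+lp_4,\qquad p_2=p_1+kp_3+lp_4,$$
with $k,l\ge0$. If $k$ or $l$ is zero, there is nothing to prove. Otherwise set
$$X_s=\{(z,w)\in(\mathbb C^3\setminus0)\times(\mathbb C^2\setminus0):\ w_1^kz_1+w_2^lz_2=sz_3\}/\mathbb C^*,$$
with weights $(p_1',p_2',p_1,-p_3,-p_4)$. The action is proper, and it is free by admissibility. So the $X_s$ form a smooth family of complex manifolds.

For $s\ne0$, eliminating $z_3$ identifies $X_s$ with the punctured cone of $\mathcal D_{p_1',p_2',p_3,p_4}$. For $s=0$, write $(z_1,z_2)=y\,(w_2^l,-w_1^k)$. The function $y$ has weight $p_2$, so $X_0$ is the punctured cone of $\mathcal D_{p_1,p_2,p_3,p_4}$.

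Scaling $z$ defines a $\mathbb C^*$-action on the family, with each $X_s/\mathbb C^*$ compact. On both cones it has positive weight on every nonconstant monomial, so it is generated by a Reeb field in the Sasaki cone. Each contact manifold is therefore the unit level of a positive, strictly plurisubharmonic function $r$ with $r(t\cdot x)=|t|^2r(x)$. Such functions form a convex set, so by Gray's theorem the choice of $r$ does not matter.

Extend such a function from $X_0$ homogeneously to the family. By compactness, it stays strictly plurisubharmonic on $X_s$ for small $s$. Gray's theorem identifies the unit levels. ∎
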